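\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cossutta--Marshall conjecture]{On the Cossutta--Marshall conjecture and fixed vectors in local Arthur packets}
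\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Cossutta--Marshall conjecture on the Betti numbers of congruence hyperbolic manifolds defined by quadratic forms, in every dimension and every degree it covers, for principal levels prime to a fixed finite set of places. We deduce it from a multiplicity bound for non-tempered cohomological representations of arbitrary special orthogonal groups over totally real fields. The main local result is a quantitative form of the enhanced Shahidi conjecture. It bounds the space of fixed vectors in a local Arthur packet, uniformly in the parameter, the level and the prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a totally real number field with adeles $\A$, let $V$ be a non-degenerate quadratic space over $k$ of dimension $D\geq 5$, and let $\mathrm G=\SO(V)$. The cohomology of arithmetic subgroups of $\mathrm G$ away from the middle degrees comes from non-tempered automorphic representations. By Arthur's theory (\cite{Art13}), these have non-generic global Arthur parameters, so they should be rare. We study two problems.
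\begin{enumerate}
\item The growth of Betti numbers and of multiplicities in principal congruence covers.
\item Uniform bounds for the vectors fixed by a principal congruence subgroup in a local Arthur packet.
\end{enumerate}

Fix a compact open subgroup $K=\prod_v K_v$ of $\mathrm G(\A_f)$. The letter $S$ denotes a finite set of places, containing the real ones, outside which $K_v$ is the stabilizer of a self-dual lattice. For an ideal $\fn$ prime to $S$, let $Q$ be its norm, let $K(\fn)\subset K$ be the principal congruence subgroup, and put $\Gamma(\fn)=\mathrm G(k)\cap K(\fn)$. Constants implied by $\ll$ may depend on everything except $\fn$.

\subsection{The Cossutta--Marshall conjecture}
Suppose that $V$ has signature $(r,1)$ at one real place and is definite at the others. Then $X(\fn)=\Gamma(\fn)\backslash\mathbb H^r$ is a hyperbolic orbifold of finite volume. A conjecture of Gromov, which is a case of the density conjecture of Sarnak and Xue (\cite{SX91}), bounds its $d$-th Betti number by $\vol(X(\fn))^{2d/(r-1)+\epsilon}$. Cossutta and Marshall proposed a smaller exponent, the one produced by theta lifts.

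\begin{conj}[{\cite{CM13}; see \cite[\S1.3]{EGG23}}]\label{conj CM}
For $d<(r-1)/2$ and $\epsilon>0$,
\[ \dim H^d(X(\fn),\BC)\ll \vol(X(\fn))^{\frac{2d}{r}+\epsilon}.\]
\end{conj}

They proved this for $d<\lfloor r/2\rfloor/2$ in towers of level $\mathfrak c\fp^m$ with $\mathfrak c$ and $\fp$ fixed (\cite[Corollary 1.4]{CM13}). Evra, Gerbelli-Gauthier and Gustafsson proved it for $r=4$, when $\mathrm G$ is split at all finite places and the level has no small prime factors (\cite{EGG23}). We remove the conditions on $r$, $d$ and $V$.

\begin{thm}[Corollary \ref{cor Betti}]\label{thm Betti intro}
For every $V$ as above and every $K$, there is a finite set $S$ such that Conjecture \ref{conj CM} holds for all $d<(r-1)/2$, as $\fn$ runs over the ideals prime to $S$.
\end{thm}

Here $X(\fn)$ may be compact or not. The level at $S$ is arbitrary but fixed. As in \cite{EGG23}, we do not treat levels that grow at the small primes.

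\subsection{Multiplicities of cohomological representations}
Let $\pi_\infty$ be an irreducible unitary representation of $\mathrm G(k\otimes\R)$, and set
\[ m(\pi_\infty,\fn)=\sum_{\pi_f} m_{disc}(\pi_\infty\otimes\pi_f)\dim\pi_f^{K(\fn)}.\]
At each real place, write the $L$-parameter of $\pi_\infty$, in the standard representation of the dual group, as $\bigoplus_j\phi_j|\cdot|^{x_j}$ with $\phi_j$ bounded and $x_j\in\R$. Let $e(\pi_\infty)$ be the largest $|x_j|$ that occurs. Thus $e(\pi_\infty)>0$ exactly when $\pi_\infty$ is not tempered, and $e(\mathbf 1)=(D-2)/2$.

\begin{thm}[Theorem \ref{thm global}]\label{thm global intro}
Let $S$ be large enough in terms of $k$, $V$ and $K$. If $\pi_\infty$ is not tempered and has the infinitesimal character of an algebraic representation, then
\[ m(\pi_\infty,\fn)\ll [K:K(\fn)]^{\,1-\frac{2e(\pi_\infty)+1}{D-1}+\epsilon}.\]
\end{thm}

Linear interpolation between the tempered and the trivial representations would give only the exponent $1-2e(\pi_\infty)/(D-2)$. Theorem \ref{thm global intro} also bounds the $L^2$-Betti numbers of orthogonal Shimura varieties (Corollary \ref{cor Betti}). For unitary groups, endoscopic bounds of this kind are due to Marshall and Shin (\cite{MS19}), Gerbelli-Gauthier (\cite{Ger23}), and Dalal and Gerbelli-Gauthier (\cite{DG22}). For general parameters those bounds require the level to be a product of split primes, where the group is a general linear group. Orthogonal groups have no such primes.

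\subsection{Fixed vectors in local Arthur packets}
Our local result is related to the work of Hazeltine, Liu and Lo on the enhanced Shahidi conjecture (\cite{HLL24}). For symplectic and split odd special orthogonal groups, they show that a local Arthur packet has a generic member only if its Arthur $\SL_2$ is trivial. They then read the global Arthur $\SL_2$ from one local component and carry it to all other places (\cite[Proposition 6.2]{HLL24}). Our argument has a similar step, reading the $\SL_2$ at a real place and carrying it to the places dividing $\fn$. There we need to know by how much a non-generic packet is smaller than a generic representation.

Let $F/\mathbb Q_p$ be a finite unramified extension with residue field $\mathbb F_q$. Let $G$ be an unramified special orthogonal group of rank $n$ over $F$, with $u(G)$ positive roots over $\overline F$ and principal congruence subgroups $K(\ell)$. For a local Arthur parameter $\psi$ of $G$, let $\Pi_\psi$ be its packet and $\pi_\psi$ the associated representation of $\GL_{2n}(F)$.

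\begin{thm}[Theorem \ref{thm square}]\label{thm local intro}
There is a constant $C=C(n)$ such that the following hold for $p>C$ and $\ell\geq1$.
\begin{enumerate}
\item For every $\psi$,
\[ \Big(q^{-\ell u(G)}\sum_{\pi\in\Pi_\psi}\dim\pi^{K(\ell)}\Big)^2\leq C\ell^C\, q^{-\ell u(\GL_{2n})}\dim\pi_\psi^{K(\ell)}.\]
\item For every irreducible representation $\pi$ of $G(F)$, $\dim\pi^{K(\ell)}\leq C\ell^Cq^{\ell u(G)}$.
\end{enumerate}
\end{thm}

Part (1) implies the enhanced Shahidi conjecture for these groups (Remark \ref{rmk Shahidi}). Part (2) gives, for their generic representations and these subgroups, the uniform bound conjectured in \cite[Conjecture 1.3.1]{DGM25}. Neither part follows from the local character expansion alone, whose coefficients depend on the representation.

The new step is to use endoscopy in the upward direction. We regard $G\times G$ as an endoscopic group of a group of twice the rank. On that group the packet of $\psi\oplus\psi$ is induced from $\GL_{2n}$, so its size is known, and the character identity bounds the square of the size of $\Pi_\psi$. To reach the exponent in Conjecture \ref{conj CM}, we also double only a part of $\psi$, and divide by a lower bound that comes from generic representations.

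Several other ingredients are borrowed. The use of Ferrari's transfer theorem with the element $s_\psi$ is from \cite{Ger23}. Counting parameters and bounding packets separately follows \cite{MS19, EGG23}. The argument at the real places is that of Bergeron and Clozel (\cite{BC13}). Like all of these works, we take the theorems of \cite{Art13} as published. They depend on the twisted weighted fundamental lemma; see \cite{AGIKMS} for their status.

The paper is organized as follows. Section \ref{sec prel} collects notation and known results. In \S\ref{sec generic}, we prove lower bounds for generic representations and upper bounds for general linear groups. In \S\ref{sec local}, we bound local Arthur packets. In \S\ref{sec count}, we count self-dual cuspidal representations. The global theorems are proved in \S\ref{sec global}.

\section{Notation and preliminaries}\label{sec prel}

Throughout \S\S\ref{sec prel}--\ref{sec local}, $n$ is fixed and $F/\mathbb Q_p$ is a finite unramified extension, with ring of integers $\OO$, maximal ideal $\fp$ and residue field $\mathbb F_q$. We assume that $p$ is large in terms of $n$. All groups are products of general linear, symplectic and unramified special orthogonal groups, of rank at most $2n$, with their standard models over $\OO$. Let $\ell\geq1$. We write $A\lesssim B$ if $A\leq C\ell^CB$ with $C$ depending only on $n$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

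\subsection{Fixed vectors}
For such a group $G$, put $K=K(0)=G(\OO)$ and $K(j)=\ker(G(\OO)\to G(\OO/\fp^j))$. Let $B=TU$ be the standard Borel subgroup and $u(G)=\dim U$. For a representation $\pi$ of $G(F)$ of finite length, define
\[ t(\pi)=q^{-\ell u(G)}\dim\pi^{K(\ell)}.\]
Let $P$ be a standard parabolic subgroup with Levi subgroup $L$. The Iwasawa decomposition gives $\dim(\Ind_P^G\sigma)^{K(\ell)}=[G(\OO/\fp^\ell):P(\OO/\fp^\ell)]\dim\sigma^{K(\ell)\cap L}$. Hence
\begin{equation}\label{eq induction}
t(\Ind_P^G\sigma)\asymp t(\sigma).
\end{equation}

We use the vertex fixed by $K$ as origin of the standard apartment. For a point $y$ of this apartment and a relative root $\alpha$, the Moy--Prasad group $G_{y,r+}$ contains $U_\alpha\cap K(j)$ if and only if $\alpha(y)+j>r$. In particular $K(\ell)=G_{0,(\ell-1)+}$.

\subsection{Local Arthur packets}
We treat odd and even special orthogonal groups in parallel. A \emph{parameter} is an even-dimensional representation
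\begin{equation}\label{eq psi}
\psi=\bigoplus_{i\in I}\phi_i\otimes S_{b_i}
\end{equation}
of $W_F\times\SL_2(\BC)\times\SL_2(\BC)$. Here $\phi_i$ is a tempered $L$-parameter of $\GL_{m_i}(F)$, possibly reducible, and $S_b$ is the irreducible representation of dimension $b$. In the \emph{odd case} every summand in \eqref{eq psi} is symplectic. In the \emph{even case} every summand is orthogonal and $\det\psi$ is unramified. We let $G_\psi$ be the unramified special orthogonal group for which $\psi$ is a local Arthur parameter, and $\pi_\psi$ the associated representation of the general linear group. We call $\psi$ \emph{pure} if all $b_i$ have the same parity, that is, if $s_\psi=\psi(1,1,-1)$ is $\pm1$.

In the even case, representations are taken up to conjugation by the full orthogonal group, and test functions must be \emph{symmetric}, that is, invariant under conjugation by a reflection. The characteristic function of $K(\ell)$ is symmetric.

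Arthur attaches to $\psi$ a finite multi-set $\Pi_\psi$ of irreducible unitary representations of $G_\psi(F)$. Each member $\pi$ comes with a quadratic character $\langle\cdot,\pi\rangle$ of the centralizer of $\psi$, trivial on $-1$. The distribution $\Lambda_\psi(f)=\sum_{\pi\in\Pi_\psi}\langle s_\psi,\pi\rangle\tr\pi(f)$ is stable.

\begin{thm}[{\cite[Theorems 1.5.1, 2.2.1, Propositions 2.4.3, 7.4.1, 8.3.2]{Art13}}]\label{thm Arthur}\
\begin{enumerate}
\item Let $\psi=\psi_1\oplus\psi_2$ and $s=(1,-1)$. If $f_1\otimes f_2$ is a transfer of $f$ to the endoscopic group $G_{\psi_1}\times G_{\psi_2}$, then
\[ \Lambda_{\psi_1}(f_1)\Lambda_{\psi_2}(f_2)=\sum_{\pi\in\Pi_\psi}\langle ss_\psi,\pi\rangle\tr\pi(f).\]
\item The packet of $\xi\oplus\psi_0\oplus\xi^\vee$ is the multi-set of irreducible constituents of the parabolic inductions $\pi_\xi\rtimes\pi_0$, for $\pi_0\in\Pi_{\psi_0}$.
\item The packet $\Pi_\psi$ contains the $L$-packet of $\bigoplus_i\bigoplus_{j=1}^{b_i}\phi_i|\cdot|^{(b_i+1)/2-j}$.
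\item The packets with all $b_i=1$ partition the tempered dual. For each Whittaker datum, the member of such a packet that corresponds to the trivial character is generic. The same holds for symplectic groups.
\end{enumerate}
\end{thm}

Put
\[ d(\psi)=\sum_{\pi\in\Pi_\psi}\dim\pi^{K(\ell)},\qquad t(\psi)=q^{-\ell u(G_\psi)}d(\psi),\]
with $t(0)=1$. By Theorem \ref{thm Arthur}(2) and \eqref{eq induction},
\begin{equation}\label{eq induced packet}
t(\xi\oplus\psi_0\oplus\xi^\vee)\asymp t(\pi_\xi)\,t(\psi_0).
\end{equation}

\subsection{Depth and transfer}
The depth of a parameter is the least $r\geq0$ such that it is trivial on the ramification subgroup $I_F^{r+}$. The local Langlands correspondence for general linear groups preserves depth. For the other groups we need one inequality.

\begin{thm}[{\cite{GV17}, \cite{Oi23}}]\label{thm depth}
For quasi-split symplectic and special orthogonal groups and large $p$, every member of a tempered $L$-packet has depth at most that of the parameter.
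\end{thm}

The next result comes from the fundamental lemma for Lie algebras (\cite{Ngo10}) by rescaling.

\begin{thm}[{\cite[Th\'eor\`eme 3.2.3]{Fer07}}]\label{thm Ferrari}
Let $H$ be an unramified endoscopic group of $G$, and give $G(\OO)$ and $H(\OO)$ volume one. For large $p$, the function $\mathbf 1_{K(\ell)}$ has the transfer $z\,q^{-\ell(u(G)-u(H))}\mathbf 1_{K_H(\ell)}$, where $z$ is a constant with $|z|=1$.
\end{thm}

\section{Generic representations and general linear groups}\label{sec generic}

\subsection{Lower bounds for generic representations}
We say that a generic character $\vartheta$ of $U(F)$ has \emph{level $\ell$} if it is trivial on $U\cap K(\ell)$ and non-trivial on $U_\alpha\cap K(\ell-1)$ for every simple root $\alpha$. For the depth zero case of Part (1) below, compare \cite[\S6.1]{DR09}. Part (2) uses the standard Clifford theory of regular characters, as in \cite{Hil95}.

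\begin{lemma}\label{lem generic}
Let $\vartheta$ have level $\ell$, and let $\sigma$ be an irreducible $\vartheta$-generic representation of $G(F)$ of depth at most $\ell-1$.
\begin{enumerate}
\item The space $\sigma^{K(\ell)}$ contains a non-zero vector on which $U(\OO)$ acts by $\vartheta$.
\item We have $t(\sigma)\gtrsim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda$ be a non-zero Whittaker functional. The vectors fixed by some $G_{y,(\ell-1)+}$ span $\sigma$, so $\lambda(v)\neq0$ for one such vector $v$. After translating by $U(F)$, we may assume that $y$ lies in the standard apartment. Then $\vartheta$ is trivial on $U\cap G_{y,(\ell-1)+}$, which forces $\alpha(y)\leq0$ for all simple roots $\alpha$. Thus $v$ is fixed by $B^-\cap K(\ell)$, where $B^-$ is the opposite Borel subgroup. By the Iwahori factorization, the average $v'$ of $v$ over $K(\ell)$ equals its average over $U\cap K(\ell)$. Hence $\lambda(v')=\lambda(v)\neq0$. So $\lambda$ is non-zero on $\sigma^{K(\ell)}$, and Part (1) follows.

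Write $u=u(G)$. If $\ell=1$, then $\sigma^{K(1)}$ contains a constituent of a Gelfand--Graev representation of $G(\mathbb F_q)$. When the center is connected, such a constituent has degree $|G(\mathbb F_q)|_{p'}|C|_p/|C|_{p'}\asymp q^u$, where $C$ is the centralizer of a semisimple element in the finite dual group (\cite[Theorem 10.7]{DL76}). The general case follows by restriction from a regular embedding, since the restrictions have bounded length.

Now let $\ell\geq2$ and $j=\lfloor\ell/2\rfloor$. The trace form identifies the characters of the abelian group $K(\ell-j)/K(\ell)$ with $\fg(\OO/\fp^j)$. By Part (1), some character $X$ occurring in $\sigma^{K(\ell)}$ has reduction $\overline X\in Y+\mathfrak b(\mathbb F_q)$, where $Y$ is a sum of non-zero root vectors for all the negative simple roots. Such an $\overline X$ is regular. So $\operatorname{ad}\overline X$ has rank $2u$, and the $G(\mathbb F_q)$-orbit of $\overline X$ has $\gtrsim q^{2u}$ elements. For $1\leq i<j$, the stabilizer of $X$ in $K(i)$ maps into $\ker\operatorname{ad}\overline X\subset K(i)/K(i+1)$. Therefore the $K$-orbit of $X$ has $\gtrsim q^{2uj}$ elements, and all of them occur in $\sigma^{K(\ell)}$. This settles the case $\ell=2j$.

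If $\ell=2j+1$, then $K(j)/K(j+1)\cong\fg(\mathbb F_q)$ acts projectively on the $X$-eigenspace. The commutator pairing is given by $(Y_1,Y_2)\mapsto\tr(\overline X[Y_1,Y_2])$ and has rank $2u$. So the eigenspace has dimension at least $q^u$, which gives Part (2) in this case too.
\end{proof}

\subsection{Upper bounds for general linear groups}
For bounds of the following kind, see \cite{Lap19, DGM25} and \cite[Appendix]{MS19}. We give proofs because the constants must be independent of $F$. The support argument is adapted from \cite{FLM12}.

\begin{lemma}\label{lem GL}
Every irreducible representation $\pi$ of $\GL_m(F)$ satisfies $t(\pi)\lesssim1$.
\end{lemma}
\begin{proof}
By \eqref{eq induction}, we may assume that $\pi$ is supercuspidal. By \cite{BK93}, it is compactly induced from the stabilizer of a point of the reduced building. So $\pi=\bigoplus_z\pi_z$, where $z$ runs over an orbit of points and $\pi_z$ is a representation of the stabilizer $G_z$. If $N$ is the unipotent radical of a proper parabolic subgroup, then $(\pi_z)_{N\cap G_z}$ is a summand of the Jacquet module $\pi_N=0$. Hence $\pi_z^{N\cap G_z}=0$.

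For a simple root $\alpha$, let $N_\alpha$ be the unipotent radical of the corresponding maximal parabolic subgroup. Let $v\in\pi^{K(\ell)}$ have a non-zero component at $z$, so that $\pi_z^{K(\ell)\cap G_z}\neq0$. Some $K$-translate $z'$ of $z$ lies in the standard apartment and has $\alpha(z')\leq0$ for all simple $\alpha$. If $\alpha(z')\leq-\ell$, then $N_\alpha\cap G_{z'}\subset K(\ell)$, a contradiction. Hence all roots have absolute value less than $m\ell$ at $z'$, and the unipotent elements of $G_z$ have entries in $\fp^{-m\ell}$. It follows that the average of $v$ over $N_\alpha(\fp^{-m\ell})$ vanishes for every $\alpha$.

Let $W_v$ be the Whittaker function of $v$ for an additive character of conductor $\OO$. The space $\pi^{K(\ell)}$ is stable under $K$. So for $a\in T(F)$ and $\kappa\in K$, we get $W_v(a\kappa)=0$ unless $-\ell\leq\operatorname{val}\alpha(a)<m\ell$ for all simple $\alpha$. The vector $v$ is determined by the restriction of $W_v$ to $\GL_{m-1}(F)$. That restriction is determined by the values $W_v(a\kappa)$ for at most $((m+1)\ell)^{m-1}$ elements $a$, with $\kappa$ running over $\GL_{m-1}(\OO/\fp^\ell)$ modulo the upper triangular unipotent matrices. There are at most $q^{\ell m(m-1)/2}$ such $\kappa$, and the lemma follows.
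\end{proof}

\begin{lemma}\label{lem Speh}
If $\phi$ is a tempered $L$-parameter of $\GL_2(F)$, then $t(\pi_{\phi\otimes S_b})\lesssim q^{-\ell b(b-1)}$.
\end{lemma}
\begin{proof}
Write $\pi_b=\pi_{\phi\otimes S_b}$ and $E_b=\pi_b^{K(\ell)}$. We must show that $\dim E_b\lesssim q^{\ell b^2}$. If $\pi_1$ is not supercuspidal, then $\pi_b$ is a subquotient of a representation induced from a character of $\GL_b\times\GL_b$, and we are done.

Suppose that $\pi_1$ is supercuspidal. Then the only non-zero proper derivative of $\pi_b$ is the second, and it is an unramified twist of $\pi_{b-1}$ (\cite[Theorem 3.5]{Zel80}). Let $N\cong F^{2b-1}$ be the unipotent radical of the mirabolic subgroup. As a representation of the mirabolic subgroup, $\pi_b$ is therefore the space of compactly supported sections of an equivariant sheaf on the non-trivial characters of $N$, with fiber $\pi_{b-1}$ up to an unramified twist.

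No twist of $\pi_b$ is unramified, so $E_b$ has no non-zero vector fixed by $\SL_{2b}(\OO)$. This group is generated by the $2b$ conjugates of $N(\OO)$ under permutation matrices. Hence
\[ \dim E_b\leq 2b\,\dim\big(E_b/E_b^{N(\OO)}\big).\]
The quotient embeds into the $K(\ell)\cap\GL_{2b-1}$-invariant sections over the set of characters that are trivial on $N(\fp^\ell)$ but not on $N(\OO)$. This set consists of $\ell$ orbits of $\GL_{2b-1}(\OO)$. Each of them splits into at most $q^{\ell(2b-1)}$ orbits of $K(\ell)\cap\GL_{2b-1}$, and each of those contributes $\dim E_{b-1}$. Thus $\dim E_b\leq2b\ell q^{\ell(2b-1)}\dim E_{b-1}$. Induction from $\dim E_0=1$ finishes the proof.
\end{proof}

\section{Fixed vectors in local Arthur packets}\label{sec local}

\subsection{Doubling the parameter}
Everything in this section rests on the following inequality. Its case of equality is the observation used in \cite{Ger23}.

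\begin{prop}\label{prop endoscopy}
If $\psi_1$ and $\psi_2$ are pure parameters, then
\[ t(\psi_1)\,t(\psi_2)\lesssim t(\psi_1\oplus\psi_2).\]
If they have opposite parities, then $t(\psi_1)\,t(\psi_2)\asymp t(\psi_1\oplus\psi_2)$.
\end{prop}
\begin{proof}
Let $\psi=\psi_1\oplus\psi_2$, $G=G_\psi$ and $H=G_{\psi_1}\times G_{\psi_2}$. Let $e_G$ and $e_H=e_1\otimes e_2$ be the idempotents of the principal congruence subgroups of level $\ell$. Since $\dim G-\dim H=2(u(G)-u(H))$, Theorem \ref{thm Ferrari} shows that $e_G$ has a transfer $c\,e_H$ with
\[ |c|=q^{-\ell(u(G)-u(H))}\frac{|G(\OO/\fp^\ell)|}{|H(\OO/\fp^\ell)|}\asymp q^{\ell(u(G)-u(H))}.\]
Purity gives $\langle s_{\psi_j},\pi\rangle=1$ on $\Pi_{\psi_j}$, so $\Lambda_{\psi_j}(e_j)=d(\psi_j)$. By Theorem \ref{thm Arthur}(1),
\[ |c|\,d(\psi_1)\,d(\psi_2)=\Big|\sum_{\pi\in\Pi_\psi}\langle ss_\psi,\pi\rangle\dim\pi^{K(\ell)}\Big|\leq d(\psi).\]
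For opposite parities we have $ss_\psi=\pm1$, and equality holds.
\end{proof}

\begin{thm}\label{thm square}
Let $G$ be an unramified special orthogonal group of rank at most $n$, and let $\psi$ be a parameter of $G$.
\begin{enumerate}
\item We have $t(\psi)^2\lesssim t(\pi_\psi)\lesssim1$.
\item If $d(\psi)\neq0$, then $\psi$ has depth at most $\ell-1$.
\item Every irreducible representation $\pi$ of $G(F)$ satisfies $t(\pi)\lesssim1$.
\end{enumerate}
\end{thm}
\begin{proof}
If $\psi$ is pure, then Proposition \ref{prop endoscopy} and \eqref{eq induced packet} give
\[ t(\psi)^2\lesssim t(\psi\oplus\psi)\asymp t(\pi_\psi).\]
In general, write $\psi=\psi_1\oplus\psi_2$ with $\psi_1,\psi_2$ pure of opposite parities. Then $t(\psi)\asymp t(\psi_1)t(\psi_2)$ by Proposition \ref{prop endoscopy}, and $t(\pi_\psi)\asymp t(\pi_{\psi_1})t(\pi_{\psi_2})$ by \eqref{eq induction}. Together with Lemma \ref{lem GL}, this proves Part (1).

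If $d(\psi)\neq0$, then $\pi_\psi^{K(\ell)}\neq0$ by Part (1), which gives Part (2). For Part (3), Lemma \ref{lem GL} and \eqref{eq induction} reduce us to a unitary supercuspidal $\pi$. It lies in a tempered packet, so Part (1) applies.
\end{proof}

\begin{remark}\label{rmk Shahidi}
If some $b_i>1$, then $\pi_\psi$ is not generic, and its local character expansion gives $t(\pi_\psi)=O(q^{-\ell})$ as $\ell\to\infty$. So $t(\psi)\to0$. For a generic representation, $t$ does not tend to zero, because a regular orbit occurs in its expansion. Hence $\Pi_\psi$ has no generic member. For large $p$ and odd orthogonal groups, this recovers the statement of \cite[Theorem 1.2]{HLL24} for bounded parameters.
\end{remark}

\subsection{Non-generic parameters}
Theorem \ref{thm square} is not sharp for a summand $\chi\otimes S_b$ with $\chi$ a character, and these are the summands responsible for the exponent in Conjecture \ref{conj CM}. For them we need a lower bound as well.

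\begin{lemma}\label{lem lower}
Let $\psi$ be as in \eqref{eq psi}, of depth at most $\ell-1$. Put $\phi_0=\bigoplus_{b_i\text{ odd}}\phi_i$ and
\[ L_\psi=\prod_{i\in I}\GL_{m_i}^{\lfloor b_i/2\rfloor}\times G_{\phi_0}.\]
Then $d(\psi)\gtrsim q^{\ell u(L_\psi)}$.
\end{lemma}
\begin{proof}
Choose $\sigma_0\in\Pi_{\phi_0}$ generic for a character of level $\ell$. Let $\sigma$ be the representation of $L_\psi(F)$ formed by $\sigma_0$ and the $\pi_{\phi_i}|\cdot|^{j-(b_i+1)/2}$ for $1\leq j\leq\lfloor b_i/2\rfloor$, in increasing order of exponents. By Theorem \ref{thm Arthur}(3), the Langlands subrepresentation $\pi$ of the induction of $\sigma$ lies in $\Pi_\psi$. By Frobenius reciprocity, $\sigma$ is a quotient of a Jacquet module of $\pi$. Jacquet's lemma then gives $\dim\pi^{K(\ell)}\geq\dim\sigma^{K(\ell)\cap L_\psi}$. The representation $\sigma$ has depth at most $\ell-1$ by Theorem \ref{thm depth}, so Lemma \ref{lem generic}(2) applies to it.
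\end{proof}

Define
\[ \beta(m)=\lfloor m/2\rfloor\big(\lfloor m/2\rfloor+1\big).\]
This function is non-decreasing, and $\beta(m)+\beta(m')\leq\beta(m+m')$. In \S\ref{sec count} it will measure the number of global choices for a summand with $m_i=m$.

\begin{thm}\label{thm local}
Let $G$ be an unramified special orthogonal group in $D\geq5$ variables, of rank $n$. Let $\psi$ be a parameter of $G$ as in \eqref{eq psi}, with $b:=b_1\geq2$. Then
\[ d(\psi)\,q^{\ell\sum_i\beta(m_i)}\lesssim q^{\ell(\dim G-Db/2)}.\]
\end{thm}
\begin{proof}
We may assume that $d(\psi)\neq0$, so that $\psi$ has depth at most $\ell-1$. Write $m=m_1$. There are two cases.

\textbf{Case 1.} Suppose $m\geq2$. Put $g=b(b-1)/2$ if $m=2$, and $g=0$ otherwise. Theorem \ref{thm square}, Lemmas \ref{lem GL} and \ref{lem Speh}, and \eqref{eq induction} give $t(\psi)\lesssim q^{-\ell g}$. Let $x=n-mb/2\geq0$. Then $\sum_{i\neq1}\beta(m_i)\leq\beta(2x)\leq x^2+x$. Put $y=n-b/2\geq1$ in the odd case and $y=0$ in the even case. Then
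\[ \dim G-u(G)-\frac{Db}{2}=n(n-b)+y=x^2+(m-1)bx+\frac{m(m-2)b^2}{4}+y.\]
So it suffices to check that
\[ \beta(m)-g\leq\big((m-1)b-1\big)x+\frac{m(m-2)b^2}{4}+y.\]
For $m\geq3$ this holds because $\beta(m)\leq m(m-2)$. For $m=2$ and $b\geq3$ the left side is negative. For $m=b=2$ it reads $1\leq x+y$, which holds because $D\neq4$.

\textbf{Case 2.} Suppose $m=1$. Then $\phi_1=\chi$ is a character with $\chi^2=1$. In the odd case $b=2a$ is even, and we put $\delta=0$. In the even case $b=2a-1$ is odd, and we put $\delta=\chi\otimes S_1$. Let $I^+$ be the set of $i\neq1$ with $b_i\equiv b\bmod2$, and let $I^-$ be the set of $i$ with $b_i\not\equiv b\bmod 2$. Let $\psi^\pm$ be the corresponding parts of $\psi$, and set
\[ \psi_0=(\chi\otimes S_b)\oplus\delta,\qquad\psi_1=(\chi\otimes S_b)\oplus\psi^+,\qquad\xi=\psi^+\oplus\delta.\]
These are pure parameters, as is $\psi^-$. Indeed, in the even case $\det\psi_0=\det\psi^-=1$ and $\det\xi=\det\psi_1=\det\psi$, even if $\chi$ is ramified.

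The group $G_{\psi_0}$ is split of rank $a$, and the Arthur $\SL_2$ of $\psi_0$ is principal. So $\Pi_{\psi_0}$ consists of a single character, the Aubert dual of a twist of the Steinberg representation (see \cite[\S A]{Xu17}). Now $\psi_1\oplus\xi=\psi^+\oplus\psi_0\oplus\psi^+$. By Proposition \ref{prop endoscopy}, Theorem \ref{thm square}(1), \eqref{eq induced packet} and Lemma \ref{lem GL},
\[ t(\psi)t(\xi)\asymp t(\psi^-)t(\psi_1)t(\xi)\lesssim t(\psi_1\oplus\xi)\asymp t(\pi_{\psi^+})t(\psi_0)\lesssim q^{-\ell u(G_{\psi_0})}.\]
Applying Lemma \ref{lem lower} to $\xi$, we obtain
\begin{equation}\label{eq case 2}
d(\psi)\lesssim q^{\ell(u(G)-u(G_{\psi_0})+u(G_\xi)-u(L_\xi))}.
\end{equation}

Let $c_\pm=\lfloor\frac12\dim\psi^\pm\rfloor$ and $c=c_++c_-=n-a$. We claim that
\begin{equation}\label{eq claim}
u(G_\xi)-u(L_\xi)+\sum_{i\in I^+}\beta(m_i)\leq c_+^2+c_+.
\end{equation}
In the odd case $u(G_\xi)=c_+^2$, and $b_i\geq2$ for $i\in I^+$. Hence
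\[ u(L_\xi)+c_+\geq\sum_{i\in I^+}\frac{m_i(m_i+1)}{2}\geq\sum_{i\in I^+}\beta(m_i).\]
In the even case $u(G_\xi)=c_+^2+c_+$. The sum $\sum_{i\in I^+}m_i=2A+1$ is odd, and $L_\xi$ has a special orthogonal factor in $2A+2$ variables. Hence $u(L_\xi)\geq A(A+1)\geq\sum_{i\in I^+}\beta(m_i)$. This proves \eqref{eq claim}.

We also have $\sum_{i\in I^-}\beta(m_i)\leq c_-^2+c_-$ and $\beta(m_1)=0$. Finally, in both cases,
\[ u(G)-u(G_{\psi_0})+c^2+c=Dc=\dim G-\frac{Db}{2}.\]
With \eqref{eq case 2} and \eqref{eq claim}, this proves the theorem.
\end{proof}

\section{Counting self-dual cuspidal representations}\label{sec count}

We return to the global notation and put $n=\lfloor D/2\rfloor$. Fix a non-trivial character $\mathbf e$ of $\A/k$. Enlarge $S$ so that the ring of $S$-integers is principal, and so that for $v\notin S$ the character $\mathbf e_v$ has conductor $\OO_v$ and the field $k_v$ satisfies the assumptions of \S\ref{sec prel}. Write $\fn=\prod_v\fp_v^{\ell_v}$. For any fixed $C$, the divisor bound gives
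\begin{equation}\label{eq divisor}
\prod_{v\mid\fn}C\ell_v^C\ll Q^\epsilon.
\end{equation}

We first bound spaces of cusp forms by the usual truncation argument.

\begin{lemma}\label{lem cusp}
Let $H$ be a split semisimple group over $k$. Fix an irreducible unitary representation $\sigma_\infty$ of $H(k\otimes\R)$ and a compact open subgroup $J=J_S\prod_{v\notin S}H(\OO_v)$ of $H(\A_f)$. For every finite-dimensional representation $\omega$ of $J/J(\fn)$,
\[ \sum_{\sigma_f}m_{cusp}(\sigma_\infty\otimes\sigma_f)\dim\Hom_J(\omega,\sigma_f)\ll Q^\epsilon\dim\omega,\]
with a constant independent of $\omega$.
\end{lemma}
\begin{proof}
Choose a unit vector $v_0\in\sigma_\infty$, finite under a maximal compact subgroup, and $h\in C_c^\infty(H(k\otimes\R))$ with $\sigma_\infty(h)v_0=v_0$. The left side is the dimension of the space $\mathcal V$ of $J$-equivariant cusp forms with values in $\omega^\vee$ and Archimedean vector $v_0$. Every $\varphi\in\mathcal V$ is fixed by convolution with $h$.

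Let $x$ lie in a Siegel set, with component $a$ in the positive real split torus, and let $\delta_B$ be the modulus character. For a fixed compact set $\Omega\subset H(\A)$, there are $O(\delta_B(a))$ elements $\gamma\in H(k)$ with $x^{-1}\gamma x\in\Omega$. Hence, for a unit vector $w\in\omega$, the functional $\varphi\mapsto\langle\varphi(x),w\rangle$ on $\mathcal V$ has norm $O(\delta_B(a)^{1/2})$. For an orthonormal basis $(\varphi_j)$ of $\mathcal V$ we get
\begin{equation}\label{eq Bessel}
\sum_j\|\varphi_j(x)\|^2\ll\delta_B(a)\dim\omega.
\end{equation}
Differentiating $h$ shows in the same way that the first derivatives of each $\varphi_j$ are $O(\delta_B(a)^{1/2})$.

Let $\alpha$ be a simple root and $N_\alpha$ the corresponding unipotent radical. The constant term of $\varphi_j$ along $N_\alpha$ vanishes. It is an average of $\varphi_j(\nu x)$ over elements $\nu\in N_\alpha(k\otimes\R)$ with $\|\log\nu\|\ll Q^C$, for a fixed $C$. For these, $\|\log(x^{-1}\nu x)\|\ll Q^C\alpha(a)^{-1}$. The mean value theorem gives
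\[ \|\varphi_j(x)\|\ll Q^C\alpha(a)^{-1}\delta_B(a)^{1/2}.\]
The invariant measure on the Siegel set has density $\delta_B(a)^{-1}$ in $a$. So for a large fixed $R$, at least half of the $L^2$-mass of each $\varphi_j$ lies in the region where $\alpha(a)\leq(2Q)^R$ for all simple $\alpha$. Integrating \eqref{eq Bessel} over that region gives $\dim\mathcal V\ll(\log2Q)^{\operatorname{rank}H}\dim\omega$.
\end{proof}

Next we count parameters through the generic members of their packets.

\begin{prop}\label{prop count}
Let $m\leq2n$. Consider the self-dual cuspidal representations $\tau$ of $\GL_m(\A)$ such that
\begin{enumerate}
\item[(i)] $\tau_\infty$ lies in a fixed finite set of tempered representations;
\item[(ii)] the depth of $\tau_v$ is at most a fixed number for finite $v\in S$;
\item[(iii)] $\tau_v$ has depth at most $\ell_v-1$ for $v\mid\fn$, and is unramified at the remaining places.
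\end{enumerate}
Their number is $\ll Q^{\beta(m)+\epsilon}$.
\end{prop}
\begin{proof}
The central character $\eta$ of $\tau$ has order at most two, and is ramified only at $S$ and $\fn$. By \eqref{eq divisor} there are $\ll Q^\epsilon$ choices for it. This settles the case $m=1$. For $m\geq2$, fix $\eta$ and let $a=\lfloor m/2\rfloor$. Define a discrete generic parameter $\phi$ of a split group $H$ by
\[ (\phi,H)=\begin{cases}(\tau,\ \SO_{2a+1})&\text{if $\tau$ is symplectic},\\
(\tau\otimes\eta,\ \Sp_{2a})&\text{if $m$ is odd},\\
(\tau\boxplus\eta,\ \Sp_{2a})&\text{if $m$ is even and $\tau$ is orthogonal}.\end{cases}\]

Let $z\in k^\times$ generate $\fn$ in the ring of $S$-integers, and consider the generic character $\vartheta(u)=\mathbf e(z^{-1}\sum_\alpha u_\alpha)$ of $U(k)\backslash U(\A)$. It has level $\ell_v$ at each $v\mid\fn$. Let $\sigma_v\in\Pi_{\phi_v}$ correspond to the trivial character for this Whittaker datum. It is $\vartheta_v$-generic by Theorem \ref{thm Arthur}(4). If $\phi_v$ is not tempered, then $\sigma_v$ is irreducibly induced from an unramified twist of the generic member of a tempered packet (see \cite[\S2.3]{HLL24}), so this causes no difficulty. By \cite[Theorem 1.5.2]{Art13}, $\sigma=\otimes_v\sigma_v$ occurs in the discrete spectrum. It is cuspidal because $\sigma_\infty$ is tempered (\cite{Wal84}). In each of the three cases, $\sigma$ and $\eta$ determine $\tau$ by strong multiplicity one.

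The representation $\sigma_\infty$ lies in a fixed finite set. Let $v\in S$ be finite. Up to unramified twist, each Levi subgroup of $H(k_v)$ has finitely many discrete parameters of bounded depth. So $\sigma_v$ lies in finitely many Bernstein components, and has non-zero vectors fixed by a fixed open compact subgroup $J_v$. For $v\notin S$ prime to $\fn$, the representation $\sigma_v$ is $H(\OO_v)$-spherical. For $v\mid\fn$, Theorem \ref{thm depth} and Lemma \ref{lem generic}(1) apply to $\sigma_v$. Hence $\Hom_J(\omega,\sigma_f)\neq0$, where
\[ \omega=\bigotimes_{v\mid\fn}\Ind_{U(\OO_v/\fp_v^{\ell_v})}^{H(\OO_v/\fp_v^{\ell_v})}\vartheta_v.\]
Since $\dim\omega\leq Q^{a^2+a}=Q^{\beta(m)}$, the proposition follows from Lemma \ref{lem cusp}.
\end{proof}

\section{Global applications}\label{sec global}

\subsection{Multiplicities}
We need only an upper bound. So we use the stable trace formula directly, and no multiplicity formula for the possibly non-quasi-split group $\mathrm G$ is required. Since $\dim\mathrm G=D(D-1)/2$ and $[K:K(\fn)]=Q^{\dim\mathrm G+o(1)}$, the following is equivalent to Theorem \ref{thm global intro}.

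\begin{thm}\label{thm global}
Suppose that $\pi_\infty$ has the infinitesimal character of an algebraic representation, and that $e=e(\pi_\infty)>0$. Then, for $\fn$ prime to $S$,
\[ m(\pi_\infty,\fn)\ll Q^{\dim\mathrm G-D(2e+1)/2+\epsilon}.\]
\end{thm}
\begin{proof}
After shrinking $K$ at $S$, we may assume that every $K_v$ is normalized by a reflection. Let $\lambda$ be the set of $\mathrm O(V\otimes\R)$-conjugates of the infinitesimal character of $\pi_\infty$. Only finitely many irreducible admissible representations have infinitesimal character in $\lambda$. So there is a symmetric $f_\infty=\otimes_{v\mid\infty}f_v$ in the Hecke algebra whose trace is $1$ on the conjugates of $\pi_\infty$ and $0$ on all the others. Let $f$ be the product of $f_\infty$ and the idempotent of $K(\fn)$.

Let $I_{disc,\lambda}(f)$ be the part of the discrete trace formula with infinitesimal character in $\lambda$. A term attached to a proper Levi subgroup involves a representation fixed by a non-trivial Weyl element, so its infinitesimal character is singular. As $\lambda$ is regular, $I_{disc,\lambda}(f)$ is a trace on the discrete spectrum, and it is at least $m(\pi_\infty,\fn)$.

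Regard $\mathrm G$ as a pure inner form of its quasi-split form, and normalize the transfer factors accordingly. They are then equivariant under the full orthogonal groups, so the transfers of $f$ can be taken symmetric. The stabilization of the trace formula and the stable multiplicity formula (\cite[\S\S3.2--3.3, Theorem 4.1.2]{Art13}; compare \cite{BC13, Tai19}) give
\begin{equation}\label{eq STF}
m(\pi_\infty,\fn)\leq I_{disc,\lambda}(f)=\sum_{(H,\psi_H)}c(H,\psi_H)\prod_v\Lambda_{\psi_{H,v}}(f_v^H).
\end{equation}
Here $H=H_1\times H_2$ runs over the elliptic endoscopic groups, which are products of quasi-split special orthogonal groups. The pair $\psi_H=(\psi_1,\psi_2)$ runs over their global Arthur parameters with infinitesimal character mapping into $\lambda$. Write
\[ \psi=\psi_1\boxplus\psi_2=\mathop{\boxplus}_i\tau_i\otimes S_{b_i},\qquad b_1=\max_ib_i,\]
with $\tau_i$ unitary cuspidal on $\GL_{m_i}(\A)$. The coefficients $c(H,\psi_H)$ are bounded in terms of $D$, and they vanish unless all $\tau_i$ are self-dual. The number of pairs $(H,\psi_H)$ giving one $\psi$ is also bounded.

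At a real place, the infinitesimal character of $\psi$ is a fixed multi-set of $2n$ elements of $\frac12\Z$. They are distinct, except that $0$ may occur twice when $D$ is even. A self-dual summand of type opposite to that of the dual group would occur twice, which is therefore impossible. So all summands have the type of the dual group. We now examine a non-zero term of \eqref{eq STF} place by place.

\textbf{Real places.} The parameter of $\tau_{i,v}$ restricts to $\BC^\times$ as a sum of characters $z^x\bar z^y$, with $x,y$ in a bounded subset of $\frac12\Z$ and $x-y\in\Z$. Thus $x+y\in\Z$. Since $\tau_{i,v}$ is unitary and generic, $|x+y|<1$. So $\tau_{i,v}$ is tempered and lies in a fixed finite set. In particular the factor at $v$ in \eqref{eq STF} is bounded.

We claim that $b_1\geq2e+1$. The Langlands exponent of a constituent of a standard module lies in the convex hull of the Weyl orbit of the exponent of that module (\cite[IV.4.13]{BW00}). So passing to constituents cannot increase the largest exponent. By induction, the twisted character of $\pi_{\psi_{j,v}}$ is a combination of twisted standard characters with all exponents at most $(b_1-1)/2$. Hence $\Lambda_{\psi_{j,v}}$ is a combination of stable standard characters with the same bound (\cite[\S2.2]{Art13}). By \cite{She82} and parabolic induction, a stable standard character of $H(k_v)$ transfers to a combination of standard characters of $\mathrm G(k_v)$ with the same $L$-parameter. So $\Lambda_{\psi_{H,v}}(f_v^H)$ is a combination of traces $\tr\pi'(f_v)$, where $\pi'$ has infinitesimal character in $\lambda$ and exponents at most $(b_1-1)/2$. The choice of $f_\infty$ now gives the claim. In particular $b_1\geq2$.

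\textbf{Finite places in $S$.} Only finitely many local endoscopic data occur, and so only finitely many functions $f_v^H$. By \cite[Corollary 2.1.2]{Art13}, each $f_v^H$ is a finite sum of products of transfers of functions on twisted general linear groups. By \cite[Theorem 2.2.1(a)]{Art13}, the factor at $v$ is then a finite sum of products of twisted traces of fixed functions on the unitary representations $\pi_{\psi_{j,v}}$. It is bounded, by uniform admissibility (\cite{Ber74}). Its non-vanishing bounds the depth of every $\tau_{i,v}$.

\textbf{Places outside $S$ and prime to $\fn$.} Here $H$ must be unramified, and $f_v^H$ is the unit of the spherical Hecke algebra. A packet contains at most one unramified representation, and contains one only if its parameter is trivial on inertia and on the Deligne $\SL_2$. See \cite[Proposition 5.5, Corollary 5.7]{HLL24} in the odd case and \cite[Proposition 6.4]{Moe09} in general. So all $\tau_{i,v}$ are unramified, and the factor at $v$ has absolute value at most $1$.

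\textbf{Places dividing $\fn$.} The group $\mathrm G$ is unramified at $v$. The character identity of \cite[Theorem 2.2.1(b)]{Art13} holds for every endoscopic datum, and gives $|\Lambda_{\psi_{H,v}}(f_v^H)|\leq d(\psi_v)$. We do not assume that the $\tau_{i,v}$ are tempered. If they are not, the packet and the identity are obtained by parabolic induction from unramified twists of a bounded parameter (\cite[\S1.5]{Art13}). Deleting the twists changes neither $d(\psi_v)$, by Theorem \ref{thm Arthur}(2), nor the numbers $m_i,b_i$, nor the depth. So \S\ref{sec local} applies. By Theorem \ref{thm square}(2), every $\tau_{i,v}$ has depth at most $\ell_v-1$.

Combining these facts with Theorem \ref{thm local} and \eqref{eq divisor}, each term of \eqref{eq STF} is
\[ \ll Q^{\dim\mathrm G-Db_1/2-\sum_i\beta(m_i)+\epsilon}.\]
We have also verified the hypotheses of Proposition \ref{prop count} for each $\tau_i$. So there are $\ll Q^{\sum_i\beta(m_i)+\epsilon}$ non-zero terms with given numbers $(m_i,b_i)_i$. There are finitely many choices for these numbers, and $b_1\geq2e+1$ for all of them. The theorem follows.
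\end{proof}

\subsection{Betti numbers}
Suppose that $V$ is definite at all real places but one. Let $X(\fn)$ be the quotient of the symmetric space by $\Gamma(\fn)$, and let $h^d_{(2)}(\fn)$ be the dimension of its space of square-integrable harmonic $d$-forms.

\begin{cor}\label{cor Betti}
Let $\fn$ run over the ideals prime to $S$.
\begin{enumerate}
\item If the signature is $(r,1)$ and $d<(r-1)/2$, then
\[ \dim H^d(X(\fn),\BC)\ll\vol(X(\fn))^{\frac{2d}{r}+\epsilon}.\]
\item If the signature is $(r,2)$ and $d<r$, then
\[ h^d_{(2)}(\fn)\ll\vol(X(\fn))^{\frac{d}{r+1}+\epsilon}.\]
\end{enumerate}
\end{cor}
\begin{proof}
Passing to a fixed subgroup of $K$ at $S$ only increases the left sides, so we may assume that $K$ is neat. Strong approximation for the spin group gives $\vol(X(\fn))\gg Q^{\dim\mathrm G-\epsilon}$. By Matsushima's formula (\cite{BW00, BG83}), $h^d_{(2)}(\fn)\ll\sum m(\pi_\infty,\fn)$. The sum is over the finitely many irreducible unitary $\pi_\infty$ with non-zero relative Lie algebra cohomology in degree $d$.

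In Part (1), these representations have $e(\pi_\infty)=(r-1)/2-d>0$ (\cite[VI.4]{BW00}), and $D-1=r$. So Theorem \ref{thm global} gives the stated bound for $h^d_{(2)}(\fn)$. For $d<(r-1)/2$ this number is the Betti number, also when $X(\fn)$ has cusps (\cite{Zuc82}).

In Part (2), $\pi_\infty$ is cohomologically induced from a Levi subgroup whose non-compact factor is $\SO(r-d',2)$ or $\mathrm U(r-d',1)$, where $d'\leq d$ is its lowest degree of cohomology. In both cases $e(\pi_\infty)=(r-d')/2$, by \cite[Theorem 6.16]{VZ84}. Since $D-1=r+1$, Theorem \ref{thm global} gives the bound.
\end{proof}

\end{document}
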